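\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\g{\mathfrak g}
\newcommand\cE{\mathcal E}
\newcommand\cD{\mathcal D}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\supp{\operatorname{supp}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\SL{\operatorname{SL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\SU{\operatorname{SU}}
\newcommand\GL{\operatorname{GL}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Ergodic theorems for non-symmetric random walks]{Ergodic theorems for non-symmetric random walks on Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove maximal, variational and pointwise ergodic theorems in $L^p$, $1<p<\infty$, for the convolution powers of an arbitrary Zariski dense probability measure on a semisimple Lie group with finite centre and no compact factors. They hold in every measure-preserving action, finite or infinite, and require no symmetry, moments, absolute continuity or spectral gap. The results extend to perfect Lie groups with such a semisimple quotient, and rest on a Poincar\'e inequality which is uniform over all unitary representations. We give applications to escape of mass and to recurrence.
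\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Ergodic theory and convolution powers}

Let a group $G$ act on the right on a $\sigma$-finite measure space $(X,m)$, preserving $m$. A probability measure $\mu$ on $G$ defines a random walk on $X$, whose law after $n$ steps is described by the operators
$$
\pi_X(\mu^{*n})f(x)=\int_G f(xg)\,d\mu^{*n}(g).
$$
The Ces\`aro means of these operators always converge almost everywhere. A basic problem is to decide when the operators themselves do. The answer is delicate already for $G=\ZZ$. An aperiodic finitely supported measure satisfies the pointwise ergodic theorem in $L^p$, $p>1$, if its mean is zero, and otherwise convergence fails even for indicator functions \cite{BJR}.

For general groups, the known positive results use symmetry of $\mu$, a spectral gap for the action, or a condition that $\mu$ be centred. We consider the standard class of walks on a semisimple Lie group, namely those whose support generates a Zariski dense subgroup. If the group is simple and has property (T), a spectral gap is always available. For $\SO^0(n,1)$ and $\SU(n,1)$ it is not, and as far as we know the problem has remained open for these groups. The following example shows the difficulty. Let
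\begin{equation}\label{eq:ab}
a=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
b=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad
\mu=\tfrac12(\delta_a+\delta_b).
\end{equation}
This measure on $\SL_2(\RR)$ has the following features.
\begin{enumerate}
\item Its convolution powers are mutually singular, so that $\mu^{*n}$ and $\mu^{*(n+1)}$ are as far apart as possible in total variation.
\item It has non-zero drift in the abelianisation of the free group $\langle a,b\rangle$. The ergodic theorem is false for actions of this group: let $a$ and $b$ act by the same irrational rotation.
\item The group $\SL_2(\RR)$ has ergodic actions without a spectral gap, and so no uniform exponential estimate is possible.
\end{enumerate}
We will show that the pointwise ergodic theorem nevertheless holds for $\mu$ in every measure-preserving action of $\SL_2(\RR)$, and that this is a general phenomenon.

\subsection{Statement of the main results}

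Let $G$ be a connected Lie group with Lie algebra $\g$ and solvable radical $R$. We consider the following two conditions.
\begin{enumerate}
\item[(G1)] $\g=[\g,\g]$, and $\g$ has no compact simple quotient.
\item[(G2)] $G/R$ has finite centre.
\end{enumerate}
They hold for every connected semisimple Lie group with finite centre and no compact factors, and also for groups such as $\SO^0(n,1)\ltimes\RR^{n+1}$, $n\ge2$. A subgroup $\Gamma\subset G$ is called \emph{Zariski dense} if $\Ad(\Gamma)$ and $\Ad(G)$ have the same Zariski closure in $\GL(\g)$. A Borel probability measure is called Zariski dense if its support generates such a subgroup. All actions are jointly measurable actions on standard $\sigma$-finite measure spaces.

Our first result, Theorem \ref{th:main1}, is the ergodic theorem. The second, Theorem \ref{th:main2}, contains the spectral estimates behind it. The third, Theorem \ref{th:main3}, concerns spaces of infinite measure.

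\subsection{The ergodic theorems}

\begin{thm}\label{th:main1}
Assume that
\begin{itemize}
\item $G$ satisfies {\rm (G1)} and {\rm (G2)},
\item $\mu$ is a Zariski dense probability measure on $G$,
\item $G$ acts on $(X,m)$ preserving the measure.
\end{itemize}
Then the following hold for every $1<p<\infty$ and $f\in L^p(X)$.
\begin{enumerate}
\item[(i)] {\rm Strong maximal inequality.}
$$
\Big\|\sup_{n\ge0}|\pi_X(\mu^{*n})f|\Big\|_{p}\ll_{\mu,p}\|f\|_p.
$$
\item[(ii)] {\rm Variational inequality.} For every $2<q<\infty$,
$$
\Big\|\sup_{n_0<n_1<\cdots}\Big(\sum_{k\ge1}\big|\pi_X(\mu^{*n_k})f-\pi_X(\mu^{*n_{k-1}})f\big|^q\Big)^{1/q}\Big\|_p\ll_{\mu,p,q}\|f\|_p.
$$
\item[(iii)] {\rm Mean and pointwise ergodic theorem.} The sequence $\pi_X(\mu^{*n})f$ converges almost everywhere and in $L^p(X)$ to a $G$-invariant function. If the action is ergodic, the limit is $m(X)^{-1}\int_X f\,dm$ when $m(X)<\infty$, and zero when $m(X)=\infty$.
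\end{enumerate}
\end{thm}

For the measure \eqref{eq:ab} the theorem says that, in every ergodic action of $\SL_2(\RR)$ preserving a probability measure,
$$
\lim_{n\to\infty}\frac1{2^n}\sum_{w\in\{a,b\}^n}f(xw)=\int_X f\,dm\quad\text{for almost every }x.
$$

Perfectness of $\g$ cannot be dropped. Among real algebraic groups with no compact simple quotient, it characterises those for which (iii) holds for all Zariski dense measures (see \S\ref{sec:sharp}). We do not treat compact simple quotients, nor the endpoint $p=1$.

\subsection{Uniform spectral estimates}

For a continuous unitary representation $\pi$ of $G$ and a vector $v$, we set
$$
\pi(\mu)=\int_G\pi(g)\,d\mu(g),\qquad
\cE_\mu(v)=\int_G\|\pi(g)v-v\|^2\,d\mu(g).
$$

\begin{thm}\label{th:main2}
Let $G$ and $\mu$ be as in Theorem \ref{th:main1}. The following estimates hold in every continuous unitary representation $\pi$, with constants independent of $\pi$.
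\begin{enumerate}
\item[(i)] {\rm Poincar\'e inequality.} For every compact $\Omega\subset G$ and every vector $v$,
$$
\sup_{g\in\Omega}\|\pi(g)v-v\|^2\ll_{\mu,\Omega}\cE_\mu(v).
$$
\item[(ii)] {\rm Numerical range.} For every unit vector $v$, the number $z=\ip{\pi(\mu)v}{v}$ satisfies
$$
|1-z|\ll_\mu 1-|z|.
$$
\item[(iii)] {\rm Analyticity.} For every $n\ge1$,
$$
\|\pi(\mu)^{n+1}-\pi(\mu)^n\|\ll_\mu n^{-1}.
$$
\end{enumerate}
\end{thm}

Note that $\mu$ may be finitely supported in (i). A vector which is almost fixed by finitely many elements could, a priori, vary rapidly under elements close to the identity. Excluding this is the main step of the proof. We cut such a vector into pieces of comparable frequency, and show that some piece is still almost fixed. At a high frequency the group $G$ looks like the abelian group $\g$. In the limit we obtain an almost invariant probability measure on $\g^*\setminus\{0\}$, which contradicts Zariski density.

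\subsection{Escape of mass and recurrence}

Let $|g|$ denote the word length with respect to a compact symmetric neighbourhood of the identity. We say that $\mu$ has a finite first moment if $\int|g|\,d\mu<\infty$. The conservative part of $\pi_X(\mu)$ is defined by the Hopf decomposition of this positive contraction of $L^1(X)$.

\begin{thm}\label{th:main3}
Assume that $G$ satisfies {\rm (G1)} and {\rm (G2)}.
\begin{enumerate}
\item[(i)] {\rm Escape of mass.} Let $\mu$ be Zariski dense, and let $\Lambda\subset G$ be a discrete subgroup of infinite covolume. For almost every $x\in\Lambda\backslash G$ and every compact $B\subset\Lambda\backslash G$,
$$
\lim_{n\to\infty}\mu^{*n}(\{g:\,xg\in B\})=0.
$$
\item[(ii)] {\rm Comparison of Green functions.} Let $\mu_1,\mu_2$ be Zariski dense with finite first moments. For every measure-preserving action on $(X,m)$ and every non-negative $f\in L^2(X)$,
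$$
\sum_{n\ge0}\ip{\pi_X(\mu_1^{*n})f}{f}\ll_{\mu_1,\mu_2}\sum_{n\ge0}\ip{\pi_X(\mu_2^{*n})f}{f}.
$$
\item[(iii)] {\rm Recurrence.} Under the assumptions of {\rm (ii)}, the operators $\pi_X(\mu_1)$ and $\pi_X(\mu_2)$ have the same conservative part.
\end{enumerate}
\end{thm}

\subsection{Comments on earlier work}

We begin with ergodic theorems for convolution powers.
\begin{itemize}
\item Symmetric measures are covered by the theorems of Stein \cite{St} and Oseledets \cite{Os}. Jones, Rosenblatt and Tempelman \cite{JRT} studied convolution powers on general groups.
\item Ergodic theorems in the presence of a spectral gap were developed by Furman and Shalom \cite{FS}. Shalom \cite{Sh} showed that a spectral gap for a non-compact simple group is inherited by its Zariski dense subgroups. Theorem \ref{th:main1} was thus known for simple groups with property (T). Theorem \ref{th:main2}(i) may be viewed as a version of Shalom's result for individual vectors, which stays uniform near the trivial representation.
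\item Dungey \cite{Du} proved analyticity of convolution operators for centred measures, under regularity and moment assumptions. The measure \eqref{eq:ab} is singular on $G$, and is not centred on the group it generates.
\item B\'enard proved escape of mass on infinite volume quotients of semisimple groups for symmetric measures \cite{B1}. For discrete quotients of groups of rank one, he showed that a Zariski dense walk with finite first moment is recurrent precisely when the geodesic flow is \cite{B2}. Theorem \ref{th:main3} removes the symmetry assumption for Zariski dense measures in the first result. It also extends the independence of $\mu$ in the second to all measure-preserving actions of the groups considered here.
\end{itemize}
The proofs borrow the following tools and ideas.
\begin{itemize}
\item The passage from analyticity to maximal and variational inequalities is due to Le Merdy and Xu \cite{LX}, together with Blunck's interpolation theorem \cite{Bl}.
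\item The use of almost invariant spectral measures on a dual vector space goes back to proofs of relative property (T), see Burger \cite{Bu}. The obstruction to such measures is Furstenberg's lemma \cite{Fu}.
\item Lemma \ref{l:local} is a variant of the IMS localisation formula for Schr\"odinger operators. Exponentiating a function of negative type, as in Section \ref{sec:poincare}, is the device used in the Delorme--Guichardet theorem (see \cite{BHV}).
\end{itemize}

\subsection{Organization of the paper}

Section \ref{sec:notation} fixes notation, and Section \ref{sec:zariski} collects the consequences of Zariski density that we need. The core of the argument is Section \ref{sec:high}, where high frequencies are excluded. We deduce the Poincar\'e inequality in Section \ref{sec:poincare}, and estimate matrix coefficients in Section \ref{sec:coeff}. The main theorems are proved in Section \ref{sec:proofs}, and examples are given in Section \ref{sec:examples}.

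\section{Basic notation}\label{sec:notation}

From now until the end of Section \ref{sec:proofs}, $G$ is a non-trivial group satisfying (G1) and (G2). Representations are unitary and strongly continuous. Implied constants may depend on $G$ and on the measures under discussion, but never on the representation or on the vector.

\subsection{Displacement}

Fix a compact symmetric neighbourhood $\Omega_0$ of the identity, and put
$$
\cD(v)=\sup_{g\in\Omega_0}\|\pi(g)v-v\|^2.
$$
The function $g\mapsto\|\pi(g)v-v\|$ is subadditive, and the powers of $\Omega_0$ exhaust $G$. Hence
\begin{equation}\label{eq:compact}
\sup_{g\in\Omega}\|\pi(g)v-v\|^2\ll_\Omega\cD(v)
\end{equation}
for every compact $\Omega$. We also note that
\begin{equation}\label{eq:dirichlet}
\cE_\mu(v)=2\re\ip{v-\pi(\mu)v}{v}.
\end{equation}

\subsection{Sobolev norms}

Fix a Euclidean structure on $\g$ with orthonormal basis $(Y_j)$, and let $d$ be the associated left-invariant Riemannian distance on $G$. The quadratic form $\|v\|^2+\sum_j\|d\pi(Y_j)v\|^2$ is closed on the dense space of $C^1$-vectors of $\pi$. There is therefore a self-adjoint operator $A=A_\pi\ge1$, whose domain is this space, such that
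$$
\|Av\|^2=\|v\|^2+\sum_j\|d\pi(Y_j)v\|^2.
$$
Put $c_g=\max\{1,\|\Ad g\|,\|\Ad g^{-1}\|\}$. For every $C^1$-vector $v$,
\begin{align}
\|A\pi(g)v\|&\le c_g\|Av\|,\label{eq:conj}\\
\|\pi(g)v-\pi(h)v\|&\le d(g,h)\|Av\|.\label{eq:lip}
\end{align}
The first bound follows from $d\pi(Y)\pi(g)=\pi(g)\,d\pi(\Ad(g^{-1})Y)$, and the second by integrating along a path.

Fix a probability density $\chi\in C_c^\infty(\g)$, and set
$$
M_r=\int_\g\chi(Y)\,\pi(\exp rY)\,dY.
$$
For small $r$ we have $M_r=\pi(f_r)$, where $f_r\in C_c^\infty(G)$ is a probability density whose right-invariant first derivatives have $L^1$-norm $O(1/r)$. Thus, for some $r_0>0$,
\begin{equation}\label{eq:smooth}
\|AM_r\|\ll1/r,\qquad 0<r\le r_0.
\end{equation}

For $i\in\ZZ$, let $P_i$ be the spectral projection of $A$ for the interval $[2^i,2^{i+1})$. These projections are mutually orthogonal, and their sum is the identity.

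\section{Consequences of Zariski density}\label{sec:zariski}

In this section $\Gamma$ is a Zariski dense subgroup of $G$. Since $G$ is connected, the Zariski closure of $\Ad(G)$ is Zariski connected, and so subgroups of finite index in $\Gamma$ are also Zariski dense. We let $G$ act on $\g^*$ by the coadjoint action.

\begin{lem}\label{l:bounded}
Let $V$ be a subquotient of the $G$-module $\g$ or $\g^*$. If the image of $\Gamma$ in $\GL(V)$ is relatively compact, then $G$ acts trivially on $V$.
\end{lem}

\begin{proof}
The group $\Gamma$ preserves a Euclidean structure on $V$, and by Zariski density so does $G$. The image of $\g$ is then a perfect subalgebra of $\mathfrak{so}(V)$, and hence is compact semisimple. It vanishes by (G1).
\end{proof}

\subsection{Almost invariant measures}

\begin{prop}\label{p:measure}
There exist a finite set $F\subset\Gamma$ and $\kappa>0$ with the following property. For every Borel probability measure $\nu$ on $\g^*\setminus\{0\}$, there are $\gamma\in F$ and a Borel set $B$ such that
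$$
|\gamma_*\nu(B)-\nu(B)|>\kappa.
$$
\end{prop}

\begin{proof}
We first show that $\Gamma$ preserves no probability measure $\nu$ on the projective space $\PP(\g^*)$. Suppose that it does. Let $k$ be the least dimension of a subspace $V\subset\g^*$ with $\nu(\PP(V))>0$. Distinct subspaces of dimension $k$ meet in a null set. Hence the largest value of $\nu(\PP(V))$ among them is attained, and only by finitely many. Let $V$ be one of these. It is stabilised by a subgroup $\Gamma'$ of finite index in $\Gamma$, and hence by $G$. As $\g$ is perfect, $G$ acts on $V$ with determinant one.

If the image of $\Gamma'$ in $\SL(V)$ were unbounded, some sequence $\gamma_n|_V/\|\gamma_n|_V\|$ with $\gamma_n\in\Gamma'$ would converge to a non-zero singular map $S$. Since $\PP(\ker S)$ is null, $\gamma_nx\to Sx$ for $\nu$-almost every $x\in\PP(V)$. The restriction of $\nu$ to $\PP(V)$ would then be carried by $\PP(SV)$, contrary to the choice of $k$. So the image is bounded, and $G$ acts trivially on $V$ by Lemma \ref{l:bounded}. The elements of $V$ therefore vanish on $[\g,\g]=\g$, which is absurd.

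The space of probability measures on $\PP(\g^*)$ is weakly compact, and those fixed by a given $\gamma$ form a closed subset. Hence some finite $F\subset\Gamma$ already has no invariant probability measure. If no $\kappa$ worked for this $F$, we could project a sequence of increasingly invariant measures to $\PP(\g^*)$ and obtain an $F$-invariant weak limit.
\end{proof}

\subsection{Invariant vectors}

The next lemma is a form of the Mautner phenomenon.

\begin{lem}\label{l:fixed}
A vector in a representation of $G$ which is fixed by $\Gamma$ is fixed by $G$.
\end{lem}

\begin{proof}
Let $S$ be the stabiliser of the vector $v$. Its Lie algebra $\mathfrak s$ is $\Ad(\Gamma)$-invariant, and hence is an ideal. Suppose that $\mathfrak s\ne\g$. The vector $\pi(g)v$ depends only on the image of $g$ in the Lie group $G/S^0$, so
$$
\theta(Y)=\|\pi(\exp Y)v-v\|
$$
is a well-defined continuous function on $\g/\mathfrak s$. It is $\Gamma$-invariant. Since $S/S^0$ is discrete, $\theta$ has a positive minimum $c$ on some small sphere centred at the origin. The connected component of the origin in $\{\theta<c\}$ is thus a bounded $\Gamma$-invariant open set. So $\Gamma$ has relatively compact image in $\GL(\g/\mathfrak s)$. By Lemma \ref{l:bounded} we get $[\g,\g]\subset\mathfrak s$, a contradiction.
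\end{proof}

\section{High frequencies and almost invariant vectors}\label{sec:high}

The aim of this section is the following qualitative form of the Poincar\'e inequality.

\begin{thm}\label{th:almost}
Let $\Gamma\subset G$ be Zariski dense, and let $v_n$ be unit vectors in representations $\pi_n$ of $G$. Assume that $\|\pi_n(\gamma)v_n-v_n\|\to0$ for every $\gamma\in\Gamma$. Then $\cD(v_n)\to0$.
\end{thm}

\subsection{Localisation in frequency}

For an integer $W\ge1$ and $t\in\ZZ$, put $Q_t=\sum_{t\le i<t+W}P_i$. Every index $i$ lies in exactly $W$ of these windows, so that
\begin{equation}\label{eq:windows}
\sum_{t\in\ZZ}\|Q_tv\|^2=W\|v\|^2.
\end{equation}

\begin{lem}\label{l:local}
For every $g\in G$ and every vector $v$,
$$
\sum_{t\in\ZZ}\|\pi(g)Q_tv-Q_tv\|^2\le2W\|\pi(g)v-v\|^2+256\,c_g^2\|v\|^2.
$$
\end{lem}

\begin{proof}
For $i\ge j$, inequality \eqref{eq:conj} gives
$$
\|P_i\pi(g)P_j\|\le2^{-i}\|A\pi(g)P_j\|\le2c_g2^{-|i-j|}.
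$$
The same bound follows for $i<j$ by taking adjoints. Hence $\pi(g)=\sum_{l\in\ZZ}U_l$, where $U_l=\sum_iP_{i+l}\pi(g)P_i$ has norm at most $2c_g2^{-|l|}$.

Let $\mathbf 1_t$ be the indicator function of $[t,t+W)$. Then
$$
[Q_t,U_l]v=\sum_i\big(\mathbf 1_t(i+l)-\mathbf 1_t(i)\big)P_{i+l}\pi(g)P_iv.
$$
The summands are orthogonal, and for a given $i$ the coefficient is non-zero for at most $2|l|$ values of $t$. Therefore
$$
\sum_t\|[Q_t,U_l]v\|^2\le8|l|\,4^{-|l|}c_g^2\|v\|^2.
$$
By Minkowski's inequality and the bound $\sum_{l\in\ZZ}|l|^{1/2}2^{-|l|}\le4$,
$$
\sum_t\|[Q_t,\pi(g)]v\|^2\le128\,c_g^2\|v\|^2.
$$
Finally, $\pi(g)Q_tv-Q_tv=Q_t(\pi(g)v-v)-[Q_t,\pi(g)]v$, and we apply \eqref{eq:windows} to the first term.
\end{proof}

\subsection{The abelian limit}

We write $A_n=A_{\pi_n}$.

\begin{lem}\label{l:limit}
Let $u_n$ be unit vectors in representations $\pi_n$, and let $\lambda_n\to\infty$. Assume that
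$$
\|A_nu_n\|=O(\lambda_n)\quad\text{and}\quad\|A_n^{-1}u_n\|\le\lambda_n^{-1}.
$$
Then there is a probability measure $\nu$ on $\g^*\setminus\{0\}$ such that for every $g\in G$ and every Borel set $B$,
$$
|g_*\nu(B)-\nu(B)|\le2\limsup_{n\to\infty}\|\pi_n(g)u_n-u_n\|.
$$
\end{lem}

\begin{proof}
We take limits along a fixed non-principal ultrafilter, and write $\Pi_n(Y)=\pi_n(\exp(Y/\lambda_n))$. Call a bounded sequence of vectors $w=(w_n)$ \emph{tame} if $\|A_nw_n\|=O(\lambda_n)$. For such a sequence define
$$
\psi_w(Y)=\lim\ip{\Pi_n(Y)w_n}{w_n},\qquad Y\in\g.
$$
By \eqref{eq:lip}, the functions under the limit are uniformly Lipschitz on bounded sets. So the convergence is locally uniform, and $\psi_w$ is continuous. For fixed $Y$ and $Z$, the Campbell--Hausdorff formula gives
$$
d\big(\exp(-Z/\lambda)\exp(Y/\lambda),\,\exp((Y-Z)/\lambda)\big)=O(\lambda^{-2}).
$$
Using \eqref{eq:lip} again, we obtain for any finite families $Z_k\in\g$ and $\alpha_k\in\mathbb C$
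\begin{equation}\label{eq:pd}
\lim\Big\|\sum_k\alpha_k\Pi_n(Z_k)w_n\Big\|^2=\sum_{k,l}\alpha_k\overline{\alpha_l}\,\psi_w(Z_k-Z_l).
\end{equation}
Thus $\psi_w$ is positive definite on the abelian group $\g$. By Bochner's theorem, $\psi_w(Y)=\int e^{i\xi(Y)}\,d\nu_w(\xi)$ for a measure $\nu_w$ on $\g^*$ of total mass $\lim\|w_n\|^2$. The right-hand side of \eqref{eq:pd} equals $\|h\|^2_{L^2(\nu_w)}$, where $h(\xi)=\sum_k\alpha_ke^{i\xi(Z_k)}$.

Put $\nu=\nu_u$, and fix $g\in G$. By \eqref{eq:conj}, the sequences $u'_n=\pi_n(g)u_n$ and $u''_n=u'_n-u_n$ are tame. Since $\psi_{u'}(Y)=\psi_u(\Ad(g^{-1})Y)$, we have $\nu_{u'}=g_*\nu$. The triangle inequality and \eqref{eq:pd} give
$$
\big|\,\|h\|_{L^2(g_*\nu)}-\|h\|_{L^2(\nu)}\big|\le\|h\|_{L^2(\nu_{u''})}
$$
for all trigonometric polynomials $h$. These are dense in $L^2(\nu+g_*\nu+\nu_{u''})$, so we may take $h$ to be the indicator function of $B$. This yields
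$$
|g_*\nu(B)^{1/2}-\nu(B)^{1/2}|\le\lim\|u''_n\|,
$$
and the required inequality follows.

It remains to see that $\nu(\{0\})=0$. For fixed $s>0$ and large $n$, \eqref{eq:smooth} gives
$$
|\ip{M_{s/\lambda_n}u_n}{u_n}|\le\|A_nM_{s/\lambda_n}u_n\|\,\|A_n^{-1}u_n\|\ll1/s.
$$
Passing to the limit, we get
$$
\Big|\int_{\g^*}\Big(\int_\g\chi(Y)e^{is\xi(Y)}\,dY\Big)d\nu(\xi)\Big|\ll1/s.
$$
As $s\to\infty$, the left-hand side tends to $\nu(\{0\})$ by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{th:almost}}

Write $P_{\ge i}=\sum_{j\ge i}P_j$. We claim that
\begin{equation}\label{eq:tight}
\lim_{i\to\infty}\limsup_{n\to\infty}\|P_{\ge i}v_n\|=0.
\end{equation}
Otherwise, after passing to a subsequence, there are $\eta>0$ and $i_n\to\infty$ such that $\|P_{\ge i_n}v_n\|^2\ge\eta$. Take $F$ and $\kappa$ from Proposition \ref{p:measure}, and fix $W$ so large that
$$
\frac{256}{\eta W}\sum_{\gamma\in F}c_\gamma^2\le\frac{\kappa^2}4.
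$$
We have $\sum_{t>i_n-W}\|Q_tv_n\|^2\ge\eta W$. Compare this with the bound of Lemma \ref{l:local}, summed over $\gamma\in F$. We find $t_n>i_n-W$ such that $Q_{t_n}v_n\ne0$ and the unit vector $u_n=Q_{t_n}v_n/\|Q_{t_n}v_n\|$ satisfies
$$
\sum_{\gamma\in F}\|\pi_n(\gamma)u_n-u_n\|^2\le\frac2\eta\sum_{\gamma\in F}\|\pi_n(\gamma)v_n-v_n\|^2+\frac{\kappa^2}4.
$$
The sum on the right tends to zero. Lemma \ref{l:limit} applies with $\lambda_n=2^{t_n}$, since the spectrum of $u_n$ lies in $[\lambda_n,2^W\lambda_n]$. It produces a probability measure $\nu$ on $\g^*\setminus\{0\}$ with $|\gamma_*\nu(B)-\nu(B)|\le\kappa$ for all $\gamma\in F$ and all $B$. This contradicts Proposition \ref{p:measure}, and proves \eqref{eq:tight}.

By \eqref{eq:lip}, for every $i\ge0$,
$$
\|\pi_n(g)v_n-\pi_n(h)v_n\|\le2\|P_{\ge i}v_n\|+2^i\,d(g,h).
$$
Together with \eqref{eq:tight}, this shows that the functions $\phi_n(g)=\ip{\pi_n(g)v_n}{v_n}$ are equicontinuous. Every subsequence thus has a further subsequence converging locally uniformly to a continuous positive definite function $\phi$, and $\phi=1$ on $\Gamma$. The cyclic vector of the representation associated with $\phi$ is fixed by $\Gamma$, and hence by $G$, by Lemma \ref{l:fixed}. So $\phi\equiv1$. Therefore $\phi_n\to1$ uniformly on $\Omega_0$, that is, $\cD(v_n)\to0$. \qed

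\section{The Poincar\'e inequality}\label{sec:poincare}

\begin{prop}\label{p:poincare}
If $\mu$ is Zariski dense, then $\cD(v)\ll\cE_\mu(v)$ for every vector $v$ in every representation.
\end{prop}

\begin{proof}
Consider real-valued continuous positive definite functions $\psi$ on $G$ with $\psi(e)=1$. We claim that there is $\varepsilon>0$ such that
\begin{equation}\label{eq:eps}
\int_G(1-\psi)\,d\mu\le\varepsilon\quad\Longrightarrow\quad\psi\ge\tfrac12\ \text{ on }\Omega_0.
\end{equation}
If not, there are such functions $\psi_n$ with $\min_{\Omega_0}\psi_n<1/2$ and $\int(1-\psi_n)\,d\mu\to0$. Passing to a subsequence, we may assume that $\psi_n\to1$ $\mu$-almost everywhere. Write $\psi_n(g)=\ip{\pi_n(g)v_n}{v_n}$. The set
$$
\Gamma=\{g\in G:\ \|\pi_n(g)v_n-v_n\|\to0\}
$$
is a subgroup of full $\mu$-measure. Its closure contains $\supp\mu$, so it is Zariski dense. By Theorem \ref{th:almost}, $\psi_n\to1$ uniformly on $\Omega_0$, a contradiction.

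Now let $v$ be any vector. For $t>0$, the function
$$
\psi_t(g)=\exp\big(-t\|\pi(g)v-v\|^2\big)=e^{-2t\|v\|^2}\exp\big(2t\re\ip{\pi(g)v}{v}\big)
$$
is positive definite, and $\int(1-\psi_t)\,d\mu\le t\,\cE_\mu(v)$. By \eqref{eq:eps}, we have $t\,\cD(v)\le\log2$ whenever $t\,\cE_\mu(v)\le\varepsilon$. Hence $\cD(v)\le\varepsilon^{-1}(\log2)\,\cE_\mu(v)$.
\end{proof}

\section{Estimates of matrix coefficients}\label{sec:coeff}

The estimates of this section do not involve the random walk. Their uniformity in $g\in G$ is what allows us to dispense with moment assumptions in Theorem \ref{th:main1}.

\subsection{Reduction to rank one}

Let $N\subset G$ be the preimage of the product of those simple factors of $G/R$ which are not locally isomorphic to $\SO^0(n,1)$ or $\SU(n,1)$. It is a closed normal subgroup. The quotient $L=G/N$ is semisimple with finite centre, possibly trivial, and all its simple factors have real rank one.

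We use the fact that \emph{the pair $(G,N)$ has relative property {\rm (T)}}. That is, every representation of $G$ with almost invariant vectors has a non-zero $N$-invariant vector. For semisimple $G$ this is the classical property (T) of the factors concerned \cite{BHV}. In general it is a theorem of Cornulier \cite[\S3]{Co}, which applies to any connected Lie group. It gives relative property (T) for the closure of $S_T[S_{nc},R]$, where $S_{nc}$ is the non-compact part of a Levi factor and $S_T$ is the product of its Kazhdan simple factors. Under (G1), $S_{nc}$ is the whole Levi factor and $[S_{nc},R]=R$, so this closure is $N$.

Let $K$ be a maximal compact subgroup of $L$, and let $H$ be its preimage in $G$.

\begin{lem}\label{l:spherical}
\begin{enumerate}
\item[(i)] For every $g\in G$ we have $g^{-1}\in HgH$.
\item[(ii)] If $v_0$ is the orthogonal projection of $v$ to the $H$-fixed vectors, then $\|v-v_0\|^2\ll\cD(v)$.
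\end{enumerate}
\end{lem}

\begin{proof}
We have $L=\exp(\mathfrak p)K$, where $\mathfrak p=\bigoplus_j\mathfrak p_j$ according to the simple factors. As these have rank one, $K$ is transitive on any product of spheres in the $\mathfrak p_j$. In particular $-Y\in\Ad(K)Y$ for all $Y\in\mathfrak p$, which gives (i).

Let $v_1$ be the projection of $v$ to the $N$-fixed vectors. This projection commutes with $G$, and its kernel has no non-zero $N$-fixed vectors. Relative property (T), applied to direct sums of such representations, gives $\|v-v_1\|^2\ll\cD(v-v_1)\le\cD(v)$. Next, $v_0$ is the average of $v_1$ over $K$, and $K$ is the image of a compact subset of $G$. Hence $\|v_1-v_0\|^2\ll\cD(v_1)\le\cD(v)$ by \eqref{eq:compact}.
\end{proof}

\subsection{The imaginary part}

\begin{prop}\label{p:imag}
For every $g\in G$ and every vector $v$,
$$
|\im\ip{\pi(g)v}{v}|\ll\|\pi(g)v-v\|^2+\cD(v).
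$$
\end{prop}

\begin{proof}
Write $v=v_0+w$ as in Lemma \ref{l:spherical}(ii). By part (i) of that lemma, $\ip{\pi(g)v_0}{v_0}$ is real. Since $w\perp v_0$, the number $\im\ip{\pi(g)v}{v}$ is the imaginary part of
$$
\ip{\pi(g)v_0-v_0}{w}+\ip{w}{\pi(g^{-1})v_0-v_0}+\ip{\pi(g)w}{w}.
$$
Moreover,
$$
\|\pi(g^{-1})v_0-v_0\|=\|\pi(g)v_0-v_0\|\le\|\pi(g)v-v\|+2\|w\|.
$$
Thus $|\im\ip{\pi(g)v}{v}|\le\|\pi(g)v-v\|^2+6\|w\|^2$, and $\|w\|^2\ll\cD(v)$.
\end{proof}

\subsection{Projective displacement}

Put $\delta_v(g)=\min_{|c|=1}\|\pi(g)v-cv\|$.

\begin{lem}\label{l:proj}
There is a compact set $\Omega_1\subset G$ such that $\cD(v)\ll\sup_{g\in\Omega_1}\delta_v(g)^2$ for every vector $v$.
\end{lem}

\begin{proof}
For $x,y\in G$, the vectors $\pi(xy)v$ and $\pi(yx)v$ are both within $\delta_v(x)+\delta_v(y)$ of the same multiple of $v$. Hence
$$
\|\pi(x^{-1}y^{-1}xy)v-v\|\le2\big(\delta_v(x)+\delta_v(y)\big).
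$$
Since $\g$ is perfect, there are $y_1,\dots,y_s\in G$ with $\sum_j(\Ad(y_j^{-1})-1)\g=\g$. The map
$$
(x_1,\dots,x_s)\mapsto\prod_{j=1}^s x_j^{-1}y_j^{-1}x_jy_j
$$
is then a submersion at $(e,\dots,e)$. So the image of $\Omega_0\times\dots\times\Omega_0$ contains a neighbourhood of $e$, and a fixed power of this neighbourhood contains $\Omega_0$. We may take $\Omega_1=\Omega_0\cup\{y_1,\dots,y_s\}$.
\end{proof}

\subsection{Linear growth}

The following estimate is needed only for Theorem \ref{th:main3}.

\begin{prop}\label{p:growth}
For every $g\in G$ and every vector $v$,
$$
\|\pi(g)v-v\|^2\ll(1+|g|)\,\cD(v).
$$
\end{prop}

\begin{proof}
By Lemma \ref{l:spherical}(ii) we may assume that $v$ is $H$-fixed, and that $\pi$ is a representation of $L$. Normalise the symmetric space of each simple factor to have curvature at most $-1$. The image of $g$ in $L$ has the form $\exp(Z_1)\cdots\exp(Z_s)k$, with $k\in K$, $Z_j\in\mathfrak p_j$ and $|Z_j|\ll1+|g|$. So it suffices to fix a unit vector $Z\in\mathfrak p_j$ and to show that
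$$
\theta(r):=\|\pi(\exp rZ)v-v\|\ll(1+r)^{1/2}\Delta,\qquad\text{where }\Delta=\cD(v)^{1/2}.
$$
The function $\theta$ does not depend on the choice of $Z$ in the unit sphere of $\mathfrak p_j$. It is subadditive, and so $\theta(r)\ll(1+r)\Delta$.

Let $r\ge1$ and $x=\exp rZ$. The compression $S$ of $\pi(x)$ to the $K$-fixed vectors is a contraction, and it is self-adjoint by Lemma \ref{l:spherical}(i). Thus $1-S^2\le2(1-S)$. Since $\ip{S^2v}{v}=\int_K\ip{\pi(xkx)v}{v}\,dk$, this gives
$$
\int_K\theta(\rho(k))^2\,dk\le2\,\theta(r)^2.
$$
Here $\rho(k)\le2r$ is the distance between $x^{-1}o$ and $kxo$, and $o$ is the point fixed by $K$.

Let $\alpha(k)$ be the angle between $-Z$ and $\Ad(k)Z$. Comparison with the hyperbolic plane gives $\sinh(\rho(k)/2)\ge\sinh(r)\sin(\alpha(k)/2)$, whence
$$
2r-\rho(k)\le2\,|\log\sin(\alpha(k)/2)|+O(1).
$$
The right-hand side is square-integrable on $K$, because $\Ad(k)Z$ is uniformly distributed on a sphere of positive dimension. Taking $L^2(K)$-norms in $\theta(2r)\le\theta(\rho(k))+\theta(2r-\rho(k))$, we obtain
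$$
\theta(2r)\le\sqrt2\,\theta(r)+O(\Delta).
$$
By induction $\theta(2^i)\ll2^{i/2}\Delta$ for $i\ge0$. The general case follows by subadditivity from the binary expansion of $\lfloor r\rfloor$.
\end{proof}

\section{Completion of the proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:main2}}

Part (i) is Proposition \ref{p:poincare} combined with \eqref{eq:compact}. Integrating Proposition \ref{p:imag} and using (i), we also obtain
\begin{equation}\label{eq:sector}
|\im\ip{\pi(\mu)v}{v}|\ll\cE_\mu(v).
\end{equation}

To prove (ii), let $\|v\|=1$, and put $\phi(g)=\ip{\pi(g)v}{v}$, $z=\int\phi\,d\mu$ and $\eta=1-|z|$. In the representation $\pi\otimes\overline\pi$,
$$
\cE_\mu(v\otimes\overline v)=2\int_G(1-|\phi|^2)\,d\mu\le2(1-|z|^2)\le4\eta.
$$
Applying (i) to this vector, we get $1-|\phi|^2\ll\eta$ on $\Omega_1$. Since $\delta_v(g)^2=2(1-|\phi(g)|)$, Lemma \ref{l:proj} gives $\cD(v)\ll\eta$.

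Write $z=c|z|$ with $|c|=1$. Then
$$
\int_G\|\pi(g)v-cv\|^2\,d\mu(g)=2\eta.
$$
Fix a compact set $\Omega$ with $\mu(\Omega)\ge1/2$. On this set $\|\pi(g)v-v\|^2\ll\eta$, by \eqref{eq:compact}. Integrating the inequality
$$
|c-1|^2\le2\|\pi(g)v-cv\|^2+2\|\pi(g)v-v\|^2
$$
over $\Omega$, we find that $|c-1|^2\ll\eta$. Hence $\cE_\mu(v)\le4\eta+2|c-1|^2\ll\eta$. By \eqref{eq:dirichlet} and \eqref{eq:sector}, both $1-\re z$ and $|\im z|$ are $O(\eta)$. This proves (ii).

For (iii), let $T=\pi(\mu)$ and $|\lambda|>1$, and let $C$ be the constant in (ii). For a unit vector $v$, with $z$ as above,
$$
|\lambda-1|\le|\lambda-z|+C(1-|z|)\le(1+C)|\lambda-z|\le(1+C)\|(\lambda-T)v\|.
$$
So $T$ satisfies Ritt's condition
$$
\sup_{|\lambda|>1}|\lambda-1|\,\|(\lambda-T)^{-1}\|<\infty.
$$
By the theorem of Lyubich and Nagy--Zem\'anek \cite{Ly,NZ}, this condition implies that $\sup_nn\|T^{n+1}-T^n\|<\infty$. The bound is uniform in $\pi$, as one sees by passing to direct sums. \qed

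\subsection{Proof of Theorem \ref{th:main1}}

A power-bounded operator $T$ is called \emph{analytic} if $\sup_nn\|T^{n+1}-T^n\|<\infty$. We use the following two results.

\begin{thm}[Blunck \cite{Bl}]\label{th:blunck}
Let $1<p_0,p_1<\infty$. An operator which is power-bounded on $L^{p_0}(X)$ and $L^{p_1}(X)$, and analytic on $L^{p_0}(X)$, is analytic on $L^p(X)$ for every $p$ strictly between $p_0$ and $p_1$.
\end{thm}

\begin{thm}[Le Merdy--Xu \cite{LX}]\label{th:lx}
Let $1<p<\infty$ and $2<q<\infty$, and let $T$ be a positive analytic contraction of $L^p(X)$. Then the pointwise $q$-variation of the sequence $(T^nf)_{n\ge0}$ has $L^p$-norm $O_{T,p,q}(\|f\|_p)$.
\end{thm}

The formula $\pi_X(g)f(x)=f(xg)$ defines a continuous unitary representation on $L^2(X)$. The operator $T=\pi_X(\mu)$ is a positive contraction of every $L^p(X)$, and $T^n=\pi_X(\mu^{*n})$. It is analytic on $L^2(X)$ by Theorem \ref{th:main2}(iii), and hence on $L^p(X)$ for all $1<p<\infty$ by Theorem \ref{th:blunck}.

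Theorem \ref{th:lx} now gives (ii). It also gives (i), because the supremum of a sequence is bounded by its first term plus its $q$-variation. The constants can be chosen independently of the action, since a countable disjoint union of actions is again an action of the kind considered.

A sequence of finite $q$-variation converges. So $T^nf$ converges almost everywhere, and also in $L^p(X)$, by (i) and dominated convergence. For $f\in L^2(X)$, the limit is the orthogonal projection of $f$ to the $T$-fixed vectors. By \eqref{eq:dirichlet} and Proposition \ref{p:poincare}, these are exactly the $G$-fixed vectors. This identifies the limit for $f\in L^2(X)\cap L^p(X)$, and (iii) follows by density. \qed

\subsection{Proof of Theorem \ref{th:main3}}

By (G1) the group $G$ is unimodular. So $\Lambda\backslash G$ carries an invariant measure, which is infinite and ergodic. Part (i) follows by applying Theorem \ref{th:main1}(iii) to the indicator functions of a countable exhaustion by compact sets.

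For (ii), Propositions \ref{p:poincare} and \ref{p:growth} show that $\cE_{\mu_1}$ and $\cE_{\mu_2}$ are both comparable with $\cD$. Let $T_j=\pi_X(\mu_j)$, fix $0<s<1$, and put $B_j=1-sT_j$. The forms
$$
\beta_j(u):=\re\ip{B_ju}{u}=(1-s)\|u\|^2+\tfrac s2\,\cE_{\mu_j}(u)
$$
are comparable, uniformly in $s$. By \eqref{eq:sector} we have $|\im\ip{B_ju}{u}|\ll\beta_j(u)$. Applying the Cauchy--Schwarz inequality to the real and imaginary parts of $B_j$, we get
$$
|\ip{B_ju}{w}|\ll\beta_j(u)^{1/2}\beta_j(w)^{1/2}.
$$
Let $u_j=B_j^{-1}f=\sum_ns^nT_j^nf$. These functions are real, so that $\ip f{u_j}=\beta_j(u_j)$. Therefore
$$
\beta_1(u_1)=\ip{B_2u_2}{u_1}\ll\beta_2(u_2)^{1/2}\beta_2(u_1)^{1/2}\ll\beta_2(u_2)^{1/2}\beta_1(u_1)^{1/2}.
$$
Thus $\ip f{u_1}\ll\ip f{u_2}$, and (ii) follows on letting $s\to1$.

For (iii), we recall the Hopf decomposition $X=C\sqcup D$ of a positive contraction $T$ of $L^1(X)$ \cite[\S3.1]{Kr}. For every non-negative $f\in L^1(X)$, the sum $\sum_nT^nf$ is finite almost everywhere on $D$, and takes only the values $0$ and $\infty$ almost everywhere on $C$.

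Let $\mathcal F$ be the set of non-negative $f\in L^1(X)\cap L^2(X)$ with $\sum_n\ip{T^nf}f<\infty$. Every $f\in\mathcal F$ vanishes on $C$. Conversely, take a strictly positive $f_0\in L^1(X)\cap L^2(X)$, and put $u=\sum_nT^nf_0$. The function $f=\mathbf 1_D\,f_0/(1+u)$ is positive on $D$, and
$$
\sum_n\ip{T^nf}f\le\int_D\frac{uf_0}{1+u}\,dm\le\|f_0\|_1.
$$
Hence $\mathcal F$ determines $D$ up to a null set. By (ii), the set $\mathcal F$ is the same for $T_1$ and $T_2$. \qed

\section{Examples and applications}\label{sec:examples}

\subsection{Actions without a spectral gap}\label{sec:nogap}

Let $G=\operatorname{PSL}_2(\RR)$, and let $\Lambda$ be the kernel of a homomorphism from a cocompact surface group in $G$ onto $\ZZ$. The space $\Lambda\backslash G$ has infinite volume, and $L^2(\Lambda\backslash G)$ has almost invariant vectors. Its Poisson suspension is thus an ergodic probability-preserving action with no spectral gap. Theorem \ref{th:main1} applies to it for every Zariski dense $\mu$, however heavy its tails.

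On $\Lambda\backslash G$ itself, the walk \eqref{eq:ab} escapes to infinity in law from almost every point, by Theorem \ref{th:main3}(i).

\subsection{Products and affine groups}

Let $G=\SO^0(n,1)\times\SU(k,1)$ with $n\ge2$ and $k\ge1$, or let $G=\SO^0(n,1)\ltimes\RR^{n+1}$. These groups satisfy (G1) and (G2), and do not have property (T). Let $\Lambda$ be any discrete subgroup of $G$. By Theorem \ref{th:main3}(iii), recurrence on $\Lambda\backslash G$ is the same question for all Zariski dense walks with finite first moment. It may therefore be decided with a symmetric walk that has a continuous compactly supported density.

\subsection{On the hypotheses}\label{sec:sharp}

Suppose that a connected Lie group $G$ has a non-trivial continuous character $\omega:G\to\RR/\ZZ$. Choose an irrational $\alpha$, and a measure $\mu$ whose support is $\omega^{-1}(\alpha)$. This support generates a dense subgroup of $G$. In the action of $G$ on $\RR/\ZZ$ through $\omega$, we have
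$$
\pi_X(\mu^{*n})f(x)=f(x+n\alpha),
$$
and so the ergodic theorem fails.

Now let $G$ be the identity component of a real linear algebraic group with no compact simple quotient. Condition (G2) is automatic, and a character $\omega$ exists whenever $\g\ne[\g,\g]$. Hence the pointwise ergodic theorem holds for all Zariski dense measures on $G$, in all actions, if and only if $\g$ is perfect.

For a compact simple group, Proposition \ref{p:measure} is false. In that case Theorem \ref{th:main2}(i) would amount to a spectral gap for all dense subgroups, about which our method says nothing.

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}. Cambridge University Press, 2008.

\bibitem{BJR} A. Bellow, R. Jones and J. Rosenblatt, Almost everywhere convergence of convolution powers. \emph{Ergodic Theory Dynam. Systems} 14 (1994).

\bibitem{B1} T. B\'enard, Transience in law for symmetric random walks in infinite measure. arXiv preprint.

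\bibitem{B2} T. B\'enard, Some asymptotic properties of random walks on homogeneous spaces. \emph{J. Mod. Dyn.} 19 (2023).

\bibitem{Bl} S. Blunck, Analyticity and discrete maximal regularity on $L_p$-spaces. \emph{J. Funct. Anal.} 183 (2001).

\bibitem{Bu} M. Burger, Kazhdan constants for $\SL(3,\ZZ)$. \emph{J. Reine Angew. Math.} 413 (1991).

\bibitem{Co} Y. de Cornulier, Relative Kazhdan property. \emph{Ann. Sci. \'Ecole Norm. Sup.} 39 (2006).

\bibitem{Du} N. Dungey, Time regularity for random walks on locally compact groups. \emph{Probab. Theory Related Fields} 137 (2007).

\bibitem{FS} A. Furman and Y. Shalom, Sharp ergodic theorems for group actions and strong ergodicity. \emph{Ergodic Theory Dynam. Systems} 19 (1999).

\bibitem{Fu} H. Furstenberg, A note on Borel's density theorem. \emph{Proc. Amer. Math. Soc.} 55 (1976).

\bibitem{JRT} R. Jones, J. Rosenblatt and A. Tempelman, Ergodic theorems for convolutions of a measure on a group. \emph{Illinois J. Math.} 38 (1994).

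\bibitem{Kr} U. Krengel, \emph{Ergodic theorems}. De Gruyter, 1985.

\bibitem{LX} C. Le Merdy and Q. Xu, Strong $q$-variation inequalities for analytic semigroups. \emph{Ann. Inst. Fourier} 62 (2012).

\bibitem{Ly} Yu. Lyubich, Spectral localization, power boundedness and invariant subspaces under Ritt's type condition. \emph{Studia Math.} 134 (1999).

\bibitem{NZ} B. Nagy and J. Zem\'anek, A resolvent condition implying power boundedness. \emph{Studia Math.} 134 (1999).

\bibitem{Os} V. I. Oseledets, Markov chains, skew products and ergodic theorems for ``general'' dynamic systems. \emph{Theory Probab. Appl.} 10 (1965).

\bibitem{Sh} Y. Shalom, Explicit Kazhdan constants for representations of semisimple and arithmetic groups. \emph{Ann. Inst. Fourier} 50 (2000).

\bibitem{St} E. M. Stein, On the maximal ergodic theorem. \emph{Proc. Nat. Acad. Sci. U.S.A.} 47 (1961).

\end{thebibliography}

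\end{document}
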